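\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[A cut approach to absolutely continuous spectrum]{A cut approach to absolutely continuous spectrum of Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F65, 47A10; Secondary 20F67, 46L54, 22D25}
\keywords{Cayley graphs, Absolutely continuous spectrum, Acylindrically hyperbolic groups}

\begin{abstract}
We prove that every finitely generated acylindrically hyperbolic group has a Cayley graph with purely absolutely continuous spectrum. First, we introduce the thin cut property and show that it forces the resolvent to satisfy a perturbed semicircle equation up to the real axis. Second, we verify this property for acylindrically hyperbolic groups without non-trivial finite normal subgroups. For these groups the spectrum is one interval, and the spectral density is analytic with square root edges. An operator-valued form of the argument covers many extensions with infinite kernel, including all finitely generated central extensions.
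\end{abstract}

\maketitle

\section{Introduction}

The spectral type of Cayley graphs has lately received much attention \cite{b1,b2,bls,nac,bo}. Given a group $\Gamma$ with a finite symmetric generating set $\Omega$, the basic problem is to decide whether the adjacency operator on $\ell^2(\Gamma)$ has absolutely continuous spectrum. For virtually abelian and virtually free groups it does, apart from finitely many eigenvalues; see \cite{b2} for references. On the lamplighter group the spectrum can be pure point \cite{gz}. Bordenave \cite{b2} observes that little is known about other groups, and calls for new methods that establish absolute continuity.

The closest results known to us are the following. Commutator methods apply to certain Cayley graphs of groups with a homomorphism to $\mathbb R$ \cite{mrt}. Free products and right-angled Coxeter groups are treated in \cite{bls}. Bordenave \cite{b2} proves a logarithmic modulus of continuity for suitable operators on indicable groups. Nachmias \cite{nac} excludes eigenvalues for regular hyperbolic tilings, and Becker and Oltman \cite{bo} study absolutely continuous spectrum on the hyperbolic square lattice. These arguments use a real character, a splitting, a Coxeter structure or planarity. A hyperbolic group may have none of these, for instance when it has property (T).

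We ask which groups admit \emph{some} Cayley graph with purely absolutely continuous spectrum. Two facts motivate this formulation. First, the generating set has to be chosen: if $\Omega$ is a union of double cosets of a non-trivial finite subgroup, then $0$ is an eigenvalue. Second, the quantum mixing theorems of Bordenave, Letrouit and Sabri \cite{bls} take such a graph, with bounds on its resolvent, as their input.

In this paper we answer the question for all finitely generated acylindrically hyperbolic groups.

\begin{thma}[Corollary \ref{cor:central}]
Let $\Gamma$ be a finitely generated acylindrically hyperbolic group. Every finite subset of $\Gamma\setminus\{e\}$ is contained in a finite symmetric generating set whose Cayley graph has purely absolutely continuous spectrum with bounded density.
\end{thma}

Our approach has two parts. The analytic part rests on the \emph{thin cut property} (Definition \ref{def:thin}). This asks that any two vertices be joined by few self-avoiding paths, and be separated by a function that varies on few edges. The cuts need not be finite or of finite energy, so property (T) is no obstruction. The geometric part shows that adding many long independent loxodromic elements to any generating set produces thin cuts. When there is no finite normal subgroup, we obtain the shape of the spectral measure.

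\begin{thma}[Theorem \ref{thm:analytic}]
If moreover $\Gamma$ has no non-trivial finite normal subgroup, the generating set can be chosen so that the spectrum is an interval $[\alpha,\beta]$ and the spectral density is
\[f(E)\sqrt{(E-\alpha)(\beta-E)},\]
with $f$ positive and real analytic on $[\alpha,\beta]$. The Green function decays exponentially, uniformly in the spectral parameter.
\end{thma}

The analytic part also works over the von Neumann algebra of a normal subgroup. This takes us beyond acylindrically hyperbolic groups.

\begin{thma}[Theorem \ref{thm:extension}]
Let $\Gamma$ be finitely generated and let $N\lhd\Gamma$. Assume that $\Gamma/N$ is acylindrically hyperbolic with no non-trivial finite normal subgroup, and that some element outside $N$ centralizes $N$. Then the conclusion of Theorem A holds for $\Gamma$.
\end{thma}

Nothing else is assumed about $N$. Here are some groups to which these results apply.
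\begin{itemize}
\item Acylindrically hyperbolic groups (see the list in \cite{osin}), e.g.,
\begin{itemize}
\item all non-elementary hyperbolic groups, including those with property (T);
\item mapping class groups of closed surfaces of genus at least $2$, and $\mathrm{Out}(F_n)$ for $n\geq2$.
\end{itemize}
\item Groups with an infinite kernel (Corollary \ref{cor:central}), e.g.,
\begin{itemize}
\item finitely generated central extensions of these groups, and braid groups on at least three strands;
\item finitely generated semidirect products $N\rtimes Q$, where $Q$ is as in Theorem B and acts non-faithfully on $N$.
\end{itemize}
\end{itemize}
Our generating sets are large. We make no claim about the standard ones.

Several ingredients come from earlier work. The counting argument in Section \ref{sec:ah} is a variant of Gou\"ezel's pivoting technique \cite{gou}, applied to Schottky sets as in \cite{bmss}. The identity \eqref{eq:cut} is a form of the geometric resolvent identity. Equation \eqref{eq:dyson} perturbs the operator-valued semicircle equation; see \cite{hrs}. The analyticity of the density is deduced from it by the superconvergence argument of Bercovici and Voiculescu \cite{bv}.

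Section \ref{sec:prelim} fixes notation. Section \ref{sec:thin} defines the thin cut property and derives its spectral consequences. Section \ref{sec:ah} verifies the property and proves Theorem B. Theorems A and C are proved in Section \ref{sec:ext}, and Section \ref{sec:q} lists some questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Group von Neumann algebras and spectral measures}

Let $\Gamma$ be a countable group. We write $u_\gamma$ for the left regular representation, $M=L(\Gamma)$ for the von Neumann algebra it generates, and $\tau$ for the canonical trace. The adjacency operator of a Cayley graph is $\sum_{\omega\in\Omega}u_\omega$.

The \emph{spectral measure} of a self-adjoint $T\in M$ is its distribution with respect to $\tau$. Since $\tau$ is faithful, its support is the spectrum of $T$. For the same reason, $T$ has purely absolutely continuous spectrum if this measure is absolutely continuous. Put
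\[G(z)=(z-T)^{-1},\qquad \mathbb C_+=\{z:\im z>0\}.\]
If $|\tau(G(z))|\leq c$ on $\mathbb C_+$, then by Stieltjes inversion the spectral measure has a density. It is at most $c/\pi$ and equals $-\frac1\pi\im\tau(G(E+i0))$ almost everywhere.

Let $N\lhd\Gamma$, let $Q=\Gamma/N$, and let $E_N:M\to L(N)$ be the trace preserving conditional expectation. For $y\in Q$ with representative $\tilde y\in\Gamma$, put
\[M_y=u_{\tilde y}L(N),\qquad X_y=u_{\tilde y}E_N(u_{\tilde y}^*X)\quad(X\in M).\]
Then $M_xM_y\subset M_{xy}$ and $\|X_y\|\leq\|X\|$. If $\sum_y\|X_y\|$ and $\sum_y\|Y_y\|$ are finite, then $(XY)_y=\sum_uX_uY_{u^{-1}y}$.

We also need an inequality of Landau--Kolmogorov type; compare \cite{kato}.

\begin{lemma}\label{lem:diss}
Let $X$ be a bounded operator with $\im X\leq0$. Then $\|(X-\zeta)^{-1}\|\leq1/\im\zeta$ for $\zeta\in\mathbb C_+$, and $\|X\|\leq3\|X^2\|^{1/2}$.
\end{lemma}

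\begin{proof}
The first claim holds because the numerical range of $X$ lies in the closed lower half-plane. For $s>0$ we have $X+is=(X-is)^{-1}(X^2+s^2)$. Hence $\|X\|\leq2s+\|X^2\|/s$. Let $s$ tend to $\|X^2\|^{1/2}$.
\end{proof}

\subsection{Acylindrically hyperbolic groups}

An isometric action is \emph{acylindrical} if for every $r$ there are $R$ and $k$ with the following property: given two points at distance at least $R$, at most $k$ elements move both of them by at most $r$. A group $Q$ is \emph{acylindrically hyperbolic} if it acts acylindrically and non-elementarily on a hyperbolic Cayley graph with respect to some, possibly infinite, generating set \cite{osin}. We fix such a graph and denote its word length by $\ell$.

The Gromov product
\[(x|y)=\tfrac12\big(\ell(x)+\ell(y)-\ell(x^{-1}y)\big)\]
satisfies $(x|xy)=\ell(x)-(x^{-1}|y)$. For some $\delta\geq0$ it also satisfies $(x|z)\geq\min\{(x|y),(y|z)\}-\delta$. We use the latter inequality in the form
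\begin{equation}\label{eq:four}
(x|y)\leq D\ \text{ and }\ (y|z)>D+\delta\quad\Longrightarrow\quad(x|z)\leq D+\delta.
\end{equation}
For small $\kappa>0$ there is a metric $d_\kappa$ on $Q$ with
\begin{equation}\label{eq:visual}
\tfrac12e^{-\kappa(x|y)}\leq d_\kappa(x,y)\leq e^{-\kappa(x|y)}\qquad(x\neq y).
\end{equation}
This is the chain construction of \cite[III.H.3.21]{bh}, which uses only the above inequality for Gromov products.

We use the following facts.
\begin{itemize}
\item[(F1)] A loxodromic element $f$ lies in a unique maximal virtually cyclic subgroup $E(f)$, and $E(f)$ contains the normalizer of $\langle f\rangle$. If loxodromic elements $f,f'$ have a common fixed point at infinity, then $E(f)=E(f')$. See \cite[Lemma 6.5, Corollary 6.6]{dgo} and \cite[Theorem 1.1]{osin}.
\item[(F2)] The group $Q$ has a largest finite normal subgroup, its \emph{finite radical}. The quotient by it is acylindrically hyperbolic with trivial finite radical. See \cite[Theorem 2.24]{dgo} and \cite[Lemma 3.9]{mo}.
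\item[(F3)] Let the finite radical be trivial, and let $Q_0\lhd Q$ be non-trivial. For every $n$ there are pairwise non-commensurable loxodromic elements $h_1,\dots,h_n\in Q_0$ with $E(h_i)=\langle h_i\rangle$.
\end{itemize}
Here two elements are \emph{commensurable} if they have conjugate non-zero powers. For (F3), note that $Q_0$ is infinite, so it acts non-elementarily \cite[Section 7]{osin}. The largest finite subgroup normalized by $Q_0$ is normal in $Q$, hence trivial. Thus $Q_0$ is suitable in the sense of Hull, and \cite[Lemmas 5.5 and 5.6]{hull} apply.

\section{The thin cut property}\label{sec:thin}

In this section we define the thin cut property and prove that it implies absolute continuity. For a function $\chi$ on the vertices of a graph, put
\[\nabla\chi(u)=\sum_{v\sim u}|\chi(u)-\chi(v)|.\]

\begin{definition}\label{def:thin}
Let $S\not\ni e$ be a finite symmetric generating set of a group $Q$, and let $Q_0\leq Q$. The pair $(Q,S)$ has the \emph{thin cut property along $Q_0$} if there is a constant $C\geq2$ such that the following holds for infinitely many even $m$. There is a set
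\[B=\{b_1^{\pm1},\dots,b_{m/2}^{\pm1}\}\subset Q_0\setminus S,\]
where the $b_i$ freely generate a free group, such that the Cayley graph with edges $u\sim us$, $s\in A:=S\cup B$, satisfies:
\begin{itemize}
\item[(T1)] any two vertices are joined by at most $C^r$ self-avoiding paths of length $r$;
\item[(T2)] for each $y\neq e$ there is $\chi_y:Q\to[0,1]$ with $|\chi_y(e)-\chi_y(y)|\geq\frac13$, $\nabla\chi_y\leq C$, and
\[\sum_{d(x,u)=r}\nabla\chi_y(u)\leq C^rm^C\qquad(x\in Q,\ r\geq0).\]
\end{itemize}
\end{definition}

Here $d$ is the graph distance, and we write $|y|=d(e,y)$. The point of the definition is that $C$ does not depend on $m$.

For $z\in\mathbb C_+$, let $w(z)$ be the root of $w^2-zw+1=0$ with $|w|<1$. This is the Cauchy transform of the semicircle law.

\begin{theorem}\label{thm:criterion}
Let $\Sigma\not\ni e$ be a finite symmetric generating set of $\Gamma$, and let $\pi:\Gamma\to Q$ be a surjective homomorphism with kernel $N$. Put $S=\pi(\Sigma)\setminus\{e\}$. Assume that $(Q,S)$ has the thin cut property along $\pi(C_\Gamma(N))$, and let $0<\eta\leq\frac14$.

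Then there is a constant $C_1$ such that, for arbitrarily large $m$, there is a symmetric set $\Omega\supset\Sigma$ of size $|\Sigma|+m$ for which $T=m^{-1/2}\sum_{\omega\in\Omega}u_\omega$ has the following properties.
\begin{itemize}
\item[(1)] The spectrum of $T$ is purely absolutely continuous, with density at most $9/\pi$.
\item[(2)] $\|G(z)_y\|\leq36\,(C_1/\sqrt m)^{|y|}$ for all $z\in\mathbb C_+$ and $y\in Q$.
\item[(3)] $|\tau(G(z))-w(z)|\leq2\eta/\sqrt{4-E^2}$ for $z\in\mathbb C_+$ with $E=\operatorname{Re}z\in(-2,2)$.
\item[(4)] Suppose that $N=\{e\}$ and that $\eta$ is below an absolute constant. Then the spectrum is an interval $[\alpha,\beta]$, and the density is $f(E)\sqrt{(E-\alpha)(\beta-E)}$ with $f$ positive and real analytic on $[\alpha,\beta]$.
\end{itemize}
\end{theorem}

We fix the notation for the proof. Put $\sigma=|\Sigma|$ and $t=m^{-1/2}$. We take $m\geq\sigma^2$, so that $|A|\leq2m$. Choose lifts $\tilde b_i\in C_\Gamma(N)$ of the $b_i$, and let $\Omega$ consist of $\Sigma$ and the elements $\tilde b_i^{\pm1}$. Then
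\[T_b=t\,u_{\tilde b}\quad(b\in B),\qquad\|T_s\|\leq\sigma t\quad(s\in A\cup\{e\}),\qquad T_{s^{-1}}=T_s^*,\]
and the other components of $T$ vanish. The $\tilde b_i$ are free generators of a free group, so Kesten's theorem \cite{kes} gives
\[\|T\|\leq2+\sigma t\leq3.\]

A constant $K\geq1$ will be fixed first. After that $m$ is taken large, in particular so that $q:=CKt\leq\frac12$.

\subsection{A convolution estimate}

Define
\[W(y)=\sum_p\frac{(Kt)^{|p|}}{(|p|+1)^2},\]
where $p$ runs over the self-avoiding paths from $e$ to $y$, and $|p|$ is the length of $p$. Then $W(e)=1$. By (T1),
\begin{equation}\label{eq:W}
(Kt/4)^{|y|}\leq W(y)\leq2q^{|y|}\quad(y\in Q),\qquad W(s)\leq q/2\quad(s\in A).
\end{equation}

\begin{lemma}\label{lem:conv}
Fix $K$. If $m$ is large enough, then for every $y\neq e$,
\[t\sum_{u\sim v}W(u)\,|\chi_y(u)-\chi_y(v)|\,W(v^{-1}y)\leq\frac{14}K\,W(y).\]
The sum is over ordered pairs of neighbours.
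\end{lemma}

\begin{proof}
Write $\chi=\chi_y$. For $x\in Q$, let $V_r=\sum_{d(x,u)=r}\nabla\chi(u)$, and put
\[\Lambda(x):=4t\sum_{u\sim v}q^{d(x,u)+d(x,v)}|\chi(u)-\chi(v)|\leq8t\sum_{r\geq0}q^{2r}V_r.\]
For $r<2C$, the bound $V_r\leq C(2m)^r$ gives $q^{2r}V_r\leq C(2C^2K^2)^r$. For $r\geq2C$, the last condition in (T2) gives $q^{2r}V_r\leq(C^3K^2m^{-1/2})^r$. Thus $\Lambda(x)=O(t)$, uniformly in $x$ and $y$. We take $m$ so large that $\Lambda(x)\leq1/K$.

We will use the elementary bound
\begin{equation}\label{eq:seven}
\sum_{\substack{i,j\geq1\\i+j=k}}\frac1{i^2j^2}=\frac1{k^2}\sum_{\substack{i,j\geq1\\i+j=k}}\Big(\frac1i+\frac1j\Big)^2\leq\frac7{k^2}.
\end{equation}
The left side of the lemma is a sum over edges $(u,v)$, self-avoiding paths $p_1$ from $e$ to $u$, and self-avoiding paths $p_2$ from $v$ to $y$.

Case 1: $p_1$ and $p_2$ are disjoint. Together with the edge they form a self-avoiding path from $e$ to $y$ with a marked edge. We bound $|\chi(u)-\chi(v)|$ by $1$ and sum over the position of the marked edge using \eqref{eq:seven}. These terms contribute at most $7W(y)/K$.

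Case 2: $p_1$ meets $p_2$. Let $x$ be the first vertex of $p_1$ that lies on $p_2$. Following $p_1$ up to $x$, and then $p_2$, gives a self-avoiding path $p$ from $e$ to $y$. Let $k_1$ and $k_2$ be the lengths of its two parts, so that $|p_i|\geq k_i$. What remains consists of a self-avoiding path from $x$ to $u$, the edge $(u,v)$, and a self-avoiding path from $v$ to $x$. By (T1), the terms with given $p$ and $x$ add up to at most
\[\frac{(Kt)^{|p|}}{(k_1+1)^2(k_2+1)^2}\,\Lambda(x).\]
Summing over $x\in p$ using \eqref{eq:seven}, and then over $p$, gives at most $7W(y)/K$.
\end{proof}

\subsection{The equation for the resolvent}

Put $g(z)=G(z)_e\in L(N)$. The next lemma shows that $g(z)$ determines the whole resolvent.

\begin{lemma}\label{lem:dyson}
One can choose $K$, depending only on $C,\sigma,\eta$, so that the following holds for large $m$. On the ball $\{g\in L(N):\|g\|<20\}$ there are holomorphic maps $\Phi_y$, with values in $M_y$, and $h$, with values in $L(N)$, such that:
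\begin{itemize}
\item[(i)] $\|\Phi_y(g)\|\leq2\|g\|W(y)$ and $\|h(g)\|\leq\eta$ whenever $\|g\|\leq10$;
\item[(ii)] for large $|z|$ and all $y\in Q$,
\begin{equation}\label{eq:dyson}
G(z)_y=\Phi_y(g(z)),\qquad g(z)^2-zg(z)+1=-h(g(z)).
\end{equation}
\end{itemize}
If $N=\{e\}$, then $h(0)=0$ and $h$ has real Taylor coefficients.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the Banach space of families $\Phi=(\Phi_y)_{y\in Q}$, with $\Phi_y\in M_y$ and
\[\|\Phi\|=\sup_y\|\Phi_y\|/W(y)<\infty.\]
We regard $L(N)$ as the subspace of families supported at $e$. Define a bilinear map $\mathcal Q$ on $\mathcal B$ by $\mathcal Q(\Phi,\Psi)_e=0$ and
\[\mathcal Q(\Phi,\Psi)_y=\sum_{u\in Q,\ s\in A}\frac{\chi_y(u)-\chi_y(us)}{\chi_y(e)-\chi_y(y)}\,\Phi_uT_s\Psi_{(us)^{-1}y}\qquad(y\neq e).\]
By Lemma \ref{lem:conv}, its norm is at most $\varepsilon:=42\sigma/K$. We require $\varepsilon\leq1/80$.

Put $\Phi^{(1)}=g$ and $\Phi^{(k)}=\sum_{i+j=k}\mathcal Q(\Phi^{(i)},\Phi^{(j)})$. The Catalan recursion gives
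\[\|\Phi^{(k)}\|\leq(4\varepsilon)^{k-1}\|g\|^k.\]
Hence $\Phi(g)=\sum_k\Phi^{(k)}$ is holomorphic for $\|g\|<20$ and solves
\begin{equation}\label{eq:fixed}
\Phi=g+\mathcal Q(\Phi,\Phi).
\end{equation}
Also $\|\Phi(g)\|\leq2\|g\|$ for $\|g\|\leq10$. Directly from the definition, $\Phi^{(2)}_s=gT_sg$ for $s\in A$.

Next let $a=\sum_s\|T_s\|$ and let $|z|$ be large. The Neumann series gives $\sum_y\|G_y\|<\infty$ and
\[\|G_y\|\leq\frac2{|z|}\Big(\frac a{|z|}\Big)^{|y|}.\]
By \eqref{eq:W}, the family $G=(G_y)$ lies in $\mathcal B$ and has norm at most $2/|z|$. For any bounded function $\chi$ on $Q$, consider
\[\sum_u\chi(u)\Big[\big(G(z-T)\big)_u\,G_{u^{-1}y}-G_u\,\big((z-T)G\big)_{u^{-1}y}\Big].\]
We evaluate this once using $G(z-T)=(z-T)G=1$, and once by expanding $T$. All sums converge absolutely, and we obtain
\begin{equation}\label{eq:cut}
(\chi(e)-\chi(y))\,G_y=\sum_{u\in Q,\ s\in A}(\chi(u)-\chi(us))\,G_uT_sG_{(us)^{-1}y}.
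\end{equation}
Taking $\chi=\chi_y$ shows that $G$ solves \eqref{eq:fixed} with $g=g(z)$. That equation has at most one solution in the unit ball of $\mathcal B$, because $2\varepsilon<1$. Hence $G=\Phi(g(z))$ for large $|z|$.

The component at $e$ of $(z-T)G=1$ reads
\[zg-T_eg-\sum_{s\in A}T_s^*\Phi_s(g)=1.\]
The lifts $\tilde b$ centralize $N$, so $\sum_{b\in B}T_b^*gT_bg=g^2$. Therefore \eqref{eq:dyson} holds with
\[h(g)=T_eg+\sum_{s\in S}T_s^*gT_sg+\sum_{k\geq3}\sum_{s\in A}T_s^*\Phi_s^{(k)}.\]
By \eqref{eq:W} we have $\sum_{s\in A}\|T_s\|W(s)\leq\sigma CK$. So for $\|g\|\leq10$,
\[\|h(g)\|\leq10\sigma t+100\sigma^3t^2+32000\,\varepsilon^2\sigma CK.\]
The last term is an absolute constant times $\sigma^3C/K$. Choosing first $K$ and then $m$ makes the sum at most $\eta$. The final assertion is clear from the formulas.
\end{proof}

\subsection{Continuation to the real axis}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
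The function $g$ is holomorphic on $\mathbb C_+$. It satisfies $\im g\leq0$, since $E_N$ is positive. For $|z|\geq4$ we have $\|g(z)\|\leq1$, since $\|T\|\leq3$.

Let $U$ be the connected component of $\{z\in\mathbb C_+:\|g(z)\|<10\}$ that contains the points with $|z|\geq4$. By analytic continuation, \eqref{eq:dyson} holds on $U$. For $z\in U$ with $|z|\leq4$, the operator $X=g(z)-z/2$ satisfies
\[\im X\leq0,\qquad X^2=z^2/4-1-h(g(z)).\]
Lemma \ref{lem:diss} gives
\[\|g(z)\|\leq2+3\sqrt{21/4}<9.\]
Thus $\|g\|\leq9$ on $U$. It follows that $U$ is also closed in $\mathbb C_+$, so $U=\mathbb C_+$.

(1) This follows from $|\tau(G(z))|=|\tau(g(z))|\leq9$.

(2) Combine \eqref{eq:dyson}, Lemma \ref{lem:dyson}(i) and \eqref{eq:W}, and take $C_1=CK$.

(3) Let $w=w(z)$, and write $1/w=re^{i\theta}$ with $r>1$ and $0<\theta<\pi$. Then $E=(r+1/r)\cos\theta$, so $\im(1/w)\geq\frac12\sqrt{4-E^2}$. By \eqref{eq:dyson},
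\[(g-w)(g-1/w)=-h(g).\]
Lemma \ref{lem:diss} now gives $\|g-w\|\leq2\eta/\sqrt{4-E^2}$.

(4) Here $g$ is scalar. Write $h(w)/w=\sum_{k\geq0}r_kw^k$. The $r_k$ are real, and $|r_k|\leq\eta\,10^{-k-1}$ by Cauchy's estimate. Equation \eqref{eq:dyson} says that $Z(g(z))=z$, where
\[Z(w)=w+\frac1w+\sum_{k\geq0}r_kw^k.\]
For $w=se^{-i\theta}$ with $0<s\leq9$ and $0\leq\theta\leq\pi$, put $c=\cos\theta$. Then
\[Z(w)=H(s,c)-iP(s,c)\sin\theta,\]
where
\[H=\Big(s+\frac1s\Big)c+\sum_{k\geq0}r_ks^k\cos k\theta,\qquad P=s-\frac1s+\sum_{k\geq1}r_ks^k\frac{\sin k\theta}{\sin\theta}.\]
The trigonometric factors are Chebyshev polynomials in $c$. So both series are real analytic near $[0,9]\times[-1,1]$, and their $C^1$ norms are $O(\eta)$.

For small $\eta$, the function $P(\cdot,c)$ is therefore strictly increasing and has a unique zero $\varrho(c)$. By the implicit function theorem, $\varrho$ is real analytic on $[-1,1]$, and $\|\varrho-1\|_{C^1}=O(\eta)$. Hence $x(c)=H(\varrho(c),c)$ is real analytic, with $x'=2+O(\eta)>0$. Put $\alpha=x(-1)$ and $\beta=x(1)$.

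For $z\in\mathbb C_+$ we have $\im g(z)<0$ and $\im Z(g(z))>0$. Thus $P<0$ at $g(z)$, that is, $s<\varrho(c)$ there. Let $w=se^{-i\theta}$ be a limit point of $g(z)$ as $z\to E\in\mathbb R$. Then $0<s\leq\varrho(c)$ and $Z(w)=E$. There are two possibilities.
\begin{itemize}
\item If $w$ is not real, then $P(s,c)=0$. So $s=\varrho(c)$ and $E=x(c)\in(\alpha,\beta)$.
\item If $w$ is real, we use $P(s,\pm1)=sZ'(\pm s)$. It shows that $Z$ decreases on $(0,\varrho(1)]$ and on $[-\varrho(-1),0)$. So $E\geq\beta$ or $E\leq\alpha$.
\end{itemize}
The density therefore vanishes outside $(\alpha,\beta)$, and equals $\frac1\pi\varrho(c)\sqrt{1-c^2}$ at $E=x(c)$. The functions $(x(c)-\alpha)/(1+c)$ and $(\beta-x(c))/(1-c)$ are positive and real analytic on $[-1,1]$. This gives (4).
\end{proof}

\section{Acylindrically hyperbolic groups}\label{sec:ah}

In this section we establish the thin cut property. The proofs of the two theorems below follow three lemmas.

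\begin{theorem}\label{thm:thin}
Let $Q$ be an acylindrically hyperbolic group with trivial finite radical, and let $S\not\ni e$ be a finite symmetric generating set. Then $(Q,S)$ has the thin cut property along every non-trivial normal subgroup $Q_0$.
\end{theorem}

\begin{theorem}\label{thm:analytic}
Let $\Gamma$ be a finitely generated acylindrically hyperbolic group with trivial finite radical. Every finite subset of $\Gamma\setminus\{e\}$ is contained in a finite symmetric generating set for which (1)--(4) of Theorem \ref{thm:criterion} hold with $N=\{e\}$.
\end{theorem}

\subsection{Schottky sets}

Fix $m=2n$, and take $h_1,\dots,h_n\in Q_0$ as in (F3). For large $L$, choose positive powers $b_i$ of $h_i$ with $L\leq\ell(b_i)\leq2L$. Put
\[B=\{b_1^{\pm1},\dots,b_n^{\pm1}\},\qquad A=S\cup B.\]
We assume that $\ell(s)<L$ for all $s\in S$. The constants $D,D_0,D_1,\dots$ below may depend on $n$, but not on $L$.

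\begin{lemma}\label{lem:schottky}
There is $D$ such that $(a|b)\leq D$ for distinct $a,b\in B$, and such that the following holds. For each $\gamma\neq e$ there is a symmetric set $R(\gamma)\subset B$ with $|R(\gamma)|\leq6$ and
\[(a|\gamma)\leq D,\qquad(\gamma^{-1}|b)\leq D,\qquad(a|\gamma b)\leq D\qquad\text{for }a,b\in B\setminus R(\gamma).\]
\end{lemma}

\begin{proof}
By (F1), the $2n$ fixed points of the $h_i$ are distinct. So $(a|b)\leq D_0$ for distinct $a,b\in B$. Put $D_1=D_0+\delta$. By \eqref{eq:four}, for any $x$ at most one $b\in B$ has $(x|b)>D_1$. We put into $R(\gamma)$ the letters obtained in this way from $x=\gamma$ and $x=\gamma^{-1}$, together with their inverses. This uses at most four letters and gives the first two inequalities. Let $D_2=2D_1+\delta$.

Case 1: $\ell(\gamma)>D_2$. For $a,b\notin R(\gamma)$ we have
\[(\gamma|\gamma b)=\ell(\gamma)-(\gamma^{-1}|b)>D_1+\delta.\]
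So $(a|\gamma b)\leq D_1+\delta$ by \eqref{eq:four}.

Case 2: $\ell(\gamma)\leq D_2$. Fix $f,f'\in\{h_1^{\pm1},\dots,h_n^{\pm1}\}$, and put
\[\theta(\gamma)=\sup_{p,p'\geq0}(f^p|\gamma f'^{p'}).\]
The sequences $(f^p)$ and $(\gamma f'^{p'})$ are quasi-geodesic rays starting within $D_2$ of $e$, and their constants do not depend on $\gamma$. By the Morse lemma there is $D_3\geq D_2$ with the following property. Given $p_0$, there is a point $x$ such that $\gamma f'^{p_0}$ lies within $D_3$ of $x$ whenever $\theta(\gamma)$ is large enough in terms of $p_0$. Indeed, one can take for $x$ a point of the first ray whose distance from $e$ is nearest to $\ell(f'^{p_0})$.

If $\gamma$ and $\gamma'$ are two such elements, then $\gamma^{-1}\gamma'$ moves both $e$ and $f'^{p_0}$ by at most $2D_3$. Taking $p_0$ large and using acylindricity, we see that only finitely many $\gamma$ in this case have $\theta(\gamma)$ above a certain threshold. Hence there is $D_4$ such that $\theta(\gamma)>D_4$ implies $\theta(\gamma)=\infty$, for all choices of $f$ and $f'$.

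If $\theta(\gamma)=\infty$, then $\gamma f'\gamma^{-1}$ and $f$ have the same attracting point. By (F1) and (F3), $f'=f^{\pm1}$ and $\gamma\in E(f)=\langle f\rangle$. Since $\gamma\neq e$, it lies in $\langle h_i\rangle$ for at most one $i$. We add the two letters $b_i^{\pm1}$ to $R(\gamma)$. Then $(a|\gamma b)\leq D_4$ for all $a,b\notin R(\gamma)$.
\end{proof}

We put $R(e)=\varnothing$, and from now on we assume $L\geq12(D+\delta)$ and $L>0$.

\subsection{Auxiliary lemmas}

A product $x_0a_1x_1\cdots a_jx_j$, with $a_i\in B$ and $x_i\in Q$, is called \emph{aligned} if
\begin{itemize}
\item $a_i\notin R(x_{i-1})\cup R(x_i)$ for $1\leq i\leq j$;
\item $a_{i+1}\neq a_i^{-1}$ whenever $1\leq i<j$ and $x_i=e$.
\end{itemize}

\begin{lemma}\label{lem:aligned}
An aligned product satisfies $\ell(x_0a_1x_1\cdots a_jx_j)\geq jL/2$.
\end{lemma}

\begin{proof}
We may assume $j\geq1$. Put $D'=D+\delta$, $y_{j+1}=e$ and $y_i=a_ix_iy_{i+1}$. By Lemma \ref{lem:schottky}, the quantities
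\[(a_i^{-1}|x_i),\qquad(x_i^{-1}|a_{i+1}),\qquad(a_i^{-1}|x_ia_{i+1})\]
are at most $D$ whenever they are defined.

We show by downward induction that $(a_i^{-1}|x_iy_{i+1})\leq D'$. This is clear for $i=j$. Suppose that it holds for $i+1$. Then $(a_{i+1}|y_{i+1})\geq L-D'$, so \eqref{eq:four} gives
\begin{equation}\label{eq:step}
(x_i^{-1}|y_{i+1})\leq D'.
\end{equation}
Consequently
\begin{align*}
(x_ia_{i+1}|x_iy_{i+1})&=\ell(x_i)-(x_i^{-1}|a_{i+1})-(x_i^{-1}|y_{i+1})+(a_{i+1}|y_{i+1})\\
&\geq L-3D'>D'.
\end{align*}
Another application of \eqref{eq:four} completes the induction. The same argument gives \eqref{eq:step} for $i=0$.

It follows that $\ell(y_i)\geq\ell(y_{i+1})+L-4D'$ and $\ell(x_0y_1)\geq\ell(y_1)-2D'$. Hence $\ell(x_0y_1)\geq j(L-6D')\geq jL/2$.
\end{proof}

A word in $A$ is \emph{self-avoiding} if none of its non-empty subwords has product $e$. Put
\[C=4(|S|+11).\]
This constant does not depend on $n$ or $L$.

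\begin{lemma}\label{lem:count}
Fix $x\in Q$ and $r\geq0$. To each self-avoiding word $s_1\cdots s_r$ one can assign an integer $j\geq0$ so that
\[\ell(xs_1\cdots s_r)\geq jL/2,\]
and so that at most $C^rm^j$ words are assigned the value $j$.
\end{lemma}

\begin{proof}
In the sequence $x,s_1,\dots,s_r$, declare $x$ and each letter from $S$ to be a \emph{block}, and call the other letters \emph{loose}. Apply the following two moves, in any order, until neither is possible:
\begin{itemize}
\item merge two adjacent blocks;
\item if a loose letter $b$ is adjacent to a block with product $\gamma$, and $b\in R(\gamma)$, absorb $b$ into the block.
\end{itemize}
Let $a_1,\dots,a_j$ be the loose letters that remain. Then
\[xs_1\cdots s_r=x_0a_1x_1\cdots a_jx_j,\]
where each $x_i$ is the product of a block, or is $e$ if there is no block at that place. Since the word is self-avoiding, $x_i=e$ with $1\leq i<j$ occurs only when $a_i$ and $a_{i+1}$ are consecutive letters, and then $a_{i+1}\neq a_i^{-1}$. So the product is aligned, and Lemma \ref{lem:aligned} gives the length bound.

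For the count, record the moves by an ordered forest of binary trees whose leaves are $x,s_1,\dots,s_r$. The number of such forests is the Catalan number of index $r+1$, which is at most $4^r$. We label each position $1,\dots,r$ as follows.
\begin{itemize}
\item A letter from $S$ is labelled by itself.
\item An absorbed letter is labelled by its place in a fixed ordering of $R(\gamma)$, where $\gamma$ is the product of the block that absorbed it.
\item A remaining loose letter receives a special label.
\end{itemize}
There are at most $(|S|+7)^r$ labellings, and at most $m^j$ choices for the remaining loose letters. These data determine the word. Indeed, working up from the leaves, the product of a block is known before we read the label of a letter that it absorbs.
\end{proof}

\subsection{Construction of the cuts}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
Take $m>12C+|S|$. Then choose $L$ so large that, besides the earlier requirements,
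\[\zeta:=\frac{D+1/\kappa}L\leq\frac1m\qquad\text{and}\qquad e^{-\kappa L/4}\leq\frac1{2m}.\]
Reduced words in $B$ are aligned. By Lemma \ref{lem:aligned}, the $b_i$ freely generate a free group.

To prove (T1), apply Lemma \ref{lem:count} with $x=y^{-1}$. A self-avoiding word with product $y$ must be assigned $j=0$. So there are at most $C^r$ such words of length $r$.

We turn to (T2). For $a\in B$, define $\psi_a:Q\to[0,1]$ by
\[\psi_a(\gamma)=-\frac1{\kappa L}\log\max\{d_\kappa(a,\gamma),\,e^{-\kappa L}\}.\]
Let $\psi_*$ be the pointwise maximum of all the $\psi_a$ and of the indicator function of $\{e\}$. We have $\psi_a(a)=1$. Since $\kappa L\geq1$, \eqref{eq:visual} gives
\begin{gather}
0\leq\psi_a(\gamma)-\min\{1,(a|\gamma)/L\}\leq1/(\kappa L),\label{eq:approx}\\
|\psi_a(\gamma)-\psi_a(\gamma')|\leq e^{\kappa(L-(\gamma|\gamma'))}.\label{eq:lip}
\end{gather}

\emph{Separation.} Let $y\neq e$. If $\psi_a(y)\geq\frac12$ for some $a$, take $\chi_y=\psi_a$. This works because $\psi_a(e)\leq\zeta\leq\frac16$. Otherwise take $\chi_y=\psi_*$, which equals $1$ at $e$ and is less than $\frac12$ at $y$.

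\emph{The pointwise bound.} For $a,b\in B$ and $\gamma\in Q$,
\[(a|\gamma b)-(a|\gamma)=(\gamma^{-1}a|b)-(\gamma^{-1}|b).\]
By Lemma \ref{lem:schottky} and \eqref{eq:approx}, it follows that
\begin{equation}\label{eq:onestep}
|\psi_a(\gamma b)-\psi_a(\gamma)|\leq\zeta\qquad\text{if }b\notin R(\gamma)\cup R(a^{-1}\gamma).
\end{equation}
Hence $\nabla\psi_a\leq|S|+12+m\zeta\leq C$.

For $\psi_*$, note first that $\psi_*(e)=\psi_*(b)=1$ for all $b\in B$. So $\nabla\psi_*(e)\leq|S|$. Now let $\gamma\neq e$, and suppose that $b\in B$ lies outside
\[\{\gamma^{-1}\}\cup R(\gamma)\cup\bigcup_{a\in R(\gamma)}R(a^{-1}\gamma).\]
This set has at most $43$ elements. If $a\in R(\gamma)$, then \eqref{eq:onestep} applies. If $a\notin R(\gamma)$, then both $\psi_a(\gamma)$ and $\psi_a(\gamma b)$ lie in $[0,\zeta]$ by Lemma \ref{lem:schottky}. Thus $|\psi_*(\gamma b)-\psi_*(\gamma)|\leq\zeta$, and $\nabla\psi_*\leq|S|+44\leq C$.

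\emph{The bound on spheres.} Let $\chi$ be $\psi_*$ or one of the $\psi_a$, and fix $x$ and $r$. For each $u$ with $d(x,u)=r$, choose a geodesic word from $x$ to $u$. It is self-avoiding, so Lemma \ref{lem:count} assigns to it an integer $j$ with $\ell(u)\geq jL/2$.

Suppose that $j\geq12$, and let $s\in A$. Then $u$ and $us$ both differ from $e$, and $(u|us)\geq jL/2-2L$. By \eqref{eq:lip},
\[|\chi(us)-\chi(u)|\leq e^{\kappa(3L-jL/2)}\leq e^{-\kappa jL/4}\leq(2m)^{-j}.\]
For $j<12$ we use $\nabla\chi\leq C$. Since $|A|\leq2m$,
\[\sum_{d(x,u)=r}\nabla\chi(u)\leq C^r\Big(12Cm^{11}+2m\sum_{j\geq12}2^{-j}\Big)\leq C^rm^{12}\leq C^rm^C.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
Enlarge the given set to a finite symmetric generating set $\Sigma\not\ni e$. Apply Theorem \ref{thm:thin} with $Q=Q_0=\Gamma$, and then Theorem \ref{thm:criterion}. Taking $m>C_1^2$ makes the bound in (2) exponentially decaying.
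\end{proof}

\section{Groups with absolutely continuous spectrum from extensions}\label{sec:ext}

In this section we allow a non-trivial kernel. This removes the assumption on the finite radical, and also gives examples that are not acylindrically hyperbolic.

\subsection{Normal subgroups with a large centralizer}

\begin{theorem}\label{thm:extension}
Let $\Gamma$ be finitely generated and let $N\lhd\Gamma$. Assume that $\Gamma/N$ is acylindrically hyperbolic with trivial finite radical, and that $C_\Gamma(N)\not\subset N$. Then every finite subset of $\Gamma\setminus\{e\}$ is contained in a finite symmetric generating set for which (1)--(3) of Theorem \ref{thm:criterion} hold.
\end{theorem}

\begin{proof}
The centralizer $C_\Gamma(N)$ is normal in $\Gamma$. Its image in $\Gamma/N$ is therefore a non-trivial normal subgroup. Enlarge the given set to a finite symmetric generating set $\Sigma\not\ni e$, and apply Theorems \ref{thm:thin} and \ref{thm:criterion}.
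\end{proof}

\begin{corollary}\label{cor:central}
The conclusion of Theorem \ref{thm:extension} holds, for a suitable $N$, when $\Gamma$ is finitely generated and is one of the following:
\begin{itemize}
\item[(1)] an acylindrically hyperbolic group;
\item[(2)] a central extension of an acylindrically hyperbolic group;
\item[(3)] a semidirect product $N\rtimes Q$, where $Q$ is acylindrically hyperbolic with trivial finite radical and acts non-faithfully on $N$.
\end{itemize}
\end{corollary}

\begin{proof}
(1) Let $N$ be the finite radical. Its centralizer has finite index, so it is not contained in $N$. The quotient has the required form by (F2).

(2) Let $Z$ be central, with $\Gamma/Z$ acylindrically hyperbolic. Let $N$ be the preimage of the finite radical of $\Gamma/Z$. The subgroup $\Gamma_0$ that acts trivially on $N/Z$ has finite index in $\Gamma$. Sending $\gamma$ to the map $x\mapsto\gamma x\gamma^{-1}x^{-1}$ defines a homomorphism
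\[\Gamma_0\to\operatorname{Hom}(N/Z,Z)\]
with kernel $C_\Gamma(N)$. The target is abelian of finite exponent and $\Gamma_0$ is finitely generated, so the image is finite. Thus $C_\Gamma(N)$ has finite index in $\Gamma$, whereas $N$ has infinite index.

(3) The kernel of the action centralizes $N$ and is not contained in $N$.
\end{proof}

\subsection{Resolvent bounds for quantum mixing}

The theorems of \cite{bls} make two assumptions on the resolvent of the limiting Cayley graph: a two-sided bound on the imaginary part of its diagonal, and a fourth moment condition. The next statement provides both, on the bulk of the spectrum.

\begin{proposition}
Let $\Gamma$ be a finitely generated acylindrically hyperbolic group, and let $I\subset(-2,2)$ be compact. The generating set in Corollary \ref{cor:central} can be chosen so that:
\begin{itemize}
\item[(1)] $-\im\tau(G(z))$ is bounded above and below by positive constants for $\operatorname{Re}z\in I$ and $0<\im z\leq1$;
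\item[(2)] for every $p>0$,
\[\sup_{z\notin\mathbb R}\ \sum_{\gamma\in\Gamma}|\langle G(z)\delta_e,\delta_\gamma\rangle|^4\,|\gamma|^p<\infty,\]
where $|\gamma|$ is the word length in $\Gamma$.
\end{itemize}
\end{proposition}

\begin{proof}
In the region in (1), $-\im w(z)$ is bounded below by a positive constant. So (1) follows from Theorem \ref{thm:criterion}(3) with $\eta$ small.

For (2), recall that $N$ is finite. Hence at most $|N|(2m)^r$ elements $\gamma$ have $|\pi(\gamma)|=r$, and for these $|\gamma|\leq r+O(1)$. By Theorem \ref{thm:criterion}(2), each of their coefficients is at most $36(C_1/\sqrt m)^r$ for $z\in\mathbb C_+$. The same bound holds in the lower half-plane, since $G(\bar z)=G(z)^*$. The sum is therefore uniformly bounded once $m>2C_1^4$.
\end{proof}

\section{More questions}\label{sec:q}

The centralizer assumption in Theorem \ref{thm:extension} is what turns $\sum_{b\in B}T_b^*gT_b$ into $g$. Without it, this term is an average of conjugates of $g$, and our bound on $\|g\|$ breaks down.

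\begin{question}
Does every finitely generated group with an acylindrically hyperbolic quotient have a Cayley graph with purely absolutely continuous spectrum?
\end{question}

Our construction needs many generators, so it leaves the familiar generating sets untouched.

\begin{question}
Is the spectrum of a mapping class group purely absolutely continuous with respect to the Humphries generators?
\end{question}

Finally, Definition \ref{def:thin} requires free subgroups, although the proof of Theorem \ref{thm:criterion} uses them mainly to bound $\|T\|$.

\begin{question}
Do free Burnside groups of large odd exponent have Cayley graphs satisfying (T1) and (T2)? Does every finitely generated non-amenable group have a Cayley graph with some absolutely continuous spectrum?
\end{question}

\end{document}
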